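\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Par}{\par\medskip\noindent\refstepcounter{Theorem}\textbf{(\theTheorem)} }
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Af}{\mathbf{A}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\bb}{\mathfrak{b}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\ch}{ch}

\title{Scrolls and projective bundles in positive and mixed characteristic}
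\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

A smooth projective variety $X$ of dimension $n$, polarized by an ample line
bundle $L$, is a \textsf{scroll} over a normal variety $Y$ of dimension $m<n$
if there is a morphism $f:X\to Y$ with $f_*\OO_X=\OO_Y$ and
$K_X+(d+1)L=f^*H$, where $d=n-m$ and $H$ is ample. Over the complex field the
general fiber is then $\PP^d$, polarized by $\OO(1)$, but special fibers can
have larger dimension. Beltrametti and Sommese conjectured that this does not
happen if $n\geq 2m-1$ (\cite{BS1}, \cite[Conjecture 14.1.10]{BS2}). By a lemma
of Fujita (\cite[Lemma 2.12]{Fu}), $X$ is then a projective bundle over $Y$.

For complex varieties and very ample $L$ this was proved by Ein when $n>2m$
(\cite[Theorem 1.7]{Ei}) and by Wi\'sniewski when $n\geq 2m$ (\cite{Wi}). Bases
of small dimension were studied in \cite{So}, \cite{BSW} and \cite{Ti}.
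H\"oring and Novelli showed that a Mori fiber space of maximal length is
dominated birationally by a projective bundle (\cite{HN}). In positive
characteristic the only case we know in the literature is that of a base curve,
due to Kachi and Koll\'ar (\cite{KK}; see also \cite{An}). Here the vanishing
and base point free theorems are not available, and it is not clear in advance
that the general fiber is even reduced. In this paper we prove the conjecture
in every characteristic (theorem (\ref{main})). The answer has three parts: the
generic fiber of a scroll is always a projective space, $f$ is a projective
bundle outside a subset of codimension at least $d+2$ in $Y$, and hence it is a
projective bundle everywhere if $n\geq 2m-1$.

We deduce this from a statement which involves no ground field, no canonical
divisor and no morphism defined on the whole of $X$. Let $X$ be a regular
scheme, projective over an excellent local ring, and assume only that an open
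subset of $X$ is ruled by projective spaces of dimension $d$ and degree one.
We prove that the ruling extends to a projective bundle structure on $X$ if
$\dim X\leq 2d+1$ (theorem (\ref{ext})); this bound is sharp. So the theorem
also constructs the contraction, in a setting where no contraction theorem is
known. It describes the regular polarized models of projective bundles over
discrete valuation rings (corollary (\ref{models})), gives a form of the
conjecture in mixed characteristic (corollary (\ref{local})), and extends Ein's
theorem to ample line bundles in every characteristic (corollary (\ref{ein})).

The proof goes as follows. Let $F$ be a largest component of the locus where
the ruling is not defined. A comparison of Jacobian ideals shows that the
exceptional divisor of the blow-up of $F$ is itself ruled by limits of the
given projective spaces. This divisor thus carries two fibrations. We restrict
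them to a projective bundle over one limit space and obtain a relation between
Chern classes, which is impossible in small dimension.

\section{Notations and generalities}

\Par Throughout, $R$ is an excellent local ring, possibly a field, and $d$ is a
positive integer. We write $\PP(E)$ for the bundle of rank one quotients of $E$.
We use freely the dimension formula for integral projective $R$-schemes: the
dimension and the codimension of an integral closed subscheme of $T$ add up to
$\dim T$, and the generic fiber of a dominant morphism $T'\to T$ has dimension
$\dim T'-\dim T$.

\begin{Definition}
Let $X$ be an integral projective $R$-scheme and $L$ an ample line bundle on
$X$. For an $R$-scheme $T$, an $R$-morphism $\phi:\PP^d_T\to X$ is
\textsf{linear} if $\phi^*L\simeq\OO(1)$. A \textsf{linear ruling} of dimension
$d$ is a linear open immersion $\PP^d_B\to X$ with $B$ non-empty.
\end{Definition}

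If $\kappa$ is a field and $\phi:\PP^d_\kappa\to X$ is linear, the induced map
to $X_\kappa$ is finite. By the projection formula it is birational onto its
image, and the image has degree one with respect to $L$.

The next lemma is classical (see \cite{Go}). We recall the proof, which does not
depend on the characteristic.

\begin{Lemma}\label{degone}
Let $\Pi$ be an integral projective scheme of dimension $d$ over an
algebraically closed field and $L$ an ample line bundle with $L^d=1$ and
$h^0(L)\geq d+1$. Then $(\Pi,L)\simeq(\PP^d,\OO(1))$.
\end{Lemma}

\begin{proof}
We show by induction on $d\geq 0$ that a subspace $V\subset H^0(L)$ of dimension
at least $d+1$ has no base points. Let $d>0$ and $0\neq s\in V$. On the
normalization of $\Pi$ the divisor of $s$ has degree one, so it is prime; its
image $\Pi_1\subset\Pi$ has degree one. A non-zero section vanishing on $\Pi_1$
has the same divisor as $s$, so it is proportional to $s$. Hence $V|_{\Pi_1}$
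has dimension at least $d$ and the induction applies. Now $d+1$ independent
sections give a finite map $\Pi\to\PP^d$ of degree one, which is an isomorphism.
\end{proof}

\begin{Lemma}\label{flat}
Let $\XX$ be flat and projective over a noetherian local domain $A$, with an
ample line bundle $L$ and with generic fiber $(\PP^d,\OO(1))$. If the closed
fiber has pure dimension $d$ and no embedded points, then
$(\XX,L)\simeq(\PP^d_A,\OO(1))$.
\end{Lemma}

\begin{proof}
The geometric closed fiber has the same two properties and its cycle has degree
one, so it is integral. By semicontinuity and lemma (\ref{degone}) it is
$(\PP^d,\OO(1))$. Since $H^1(\PP^d,\OO(1))=0$, a basis of the sections of $L$ on
the closed fiber lifts to $\XX$. The resulting map $\XX\to\PP^d_A$ is an
isomorphism on the closed fiber, and so, by flatness, an isomorphism.
\end{proof}

\Par\label{val} Let $T$ be an integral projective $R$-scheme. A discrete
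valuation of its function field is \textsf{divisorial} if its ring is
essentially of finite type over $R$. Every non-generic point of $T$ is the
center of such a valuation: blow up its closure and normalize.

Suppose that a non-trivial valuation ring dominates $R$ and that its residue
field has transcendence degree at least $\dim T-1$ over that of $R$. Then it is
divisorial, and the transcendence degree is $\dim T-1$. Indeed, take a normal
affine model inside the valuation ring which contains $\dim T-1$ elements with
algebraically independent residues. By the dimension formula the center on this
model has codimension one.

\Par Let $g:T'\to T$ be a birational morphism, essentially of finite type,
between regular integral schemes. Locally $T'$ is defined by $N$ equations in a
localization of $\Af^N_T$, so $\Omega_{T'/T}$ is presented by a square Jacobian
matrix. Its determinant generates the \textsf{Jacobian ideal} $J_g$, which is
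the zeroth Fitting ideal of $\Omega_{T'/T}$ (see \cite{LS}). If $v$ is a
divisorial valuation with a center on $T$, we denote by $a_T(v)$ the value of
$v$ on the Jacobian ideal of $\Spec\OO_v\to T$.

\begin{Lemma}\label{jac}
With this notation:
\begin{itemize}
\item[i)] if $J_g$ has order $e$ at a point, then $\Omega_{T'/T}$ is generated
by $e$ elements at that point;
\item[ii)] $a_T(v)=a_{T'}(v)+v(J_g)$ if $v$ has a center on $T'$;
\item[iii)] if the center $t\in T$ of $v$ has codimension $c$, then
$a_T(v)\geq c-1$; equality holds for the order valuation of $\OO_{T,t}$.
\end{itemize}
\end{Lemma}

\begin{proof}
A square matrix of corank $e$ modulo the maximal ideal $\mm$ has determinant in
$\mm^e$; this gives i). The Jacobian matrix of a composition is block
triangular; this gives ii). The residue field of $v$ has transcendence degree
$c-1$ over that of $t$, so $\Omega_{\OO_v/T}$ needs at least $c-1$ generators.
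With i) this gives the inequality in iii). The equality is read off from the
chart $x_i=x_0y_i$, $1\leq i\leq c-1$, of the blow-up.
\end{proof}

\Par The following two results are used only in section \ref{secmain}.

\begin{Theorem}[Mori, Miyaoka--Mori; {\cite[II.1, II.2, II.5]{Ko}}]\label{mori}
Let $g:T\to S$ be a morphism of projective varieties over an algebraically
closed field, and assume that $T$ is smooth over an open subset
$S^\circ\subset S$, that is, $g^{-1}(S^\circ)$ is a smooth variety. Call a curve
\textsf{vertical} if $g$ maps it to a point of $S^\circ$, and measure degrees
with a fixed ample line bundle.
\begin{itemize}
\item[i)] If $C$ is vertical and $K_T\cdot C<0$, there is a vertical rational
curve through every point of $C$.
\item[ii)] At the normalization of a vertical rational curve $C$, the scheme
$\mathrm{Hom}(\PP^1,T)$ has dimension at least $-K_T\cdot C+\dim T$. If the
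image of $0$ is fixed, the dimension is at least $-K_T\cdot C$.
\item[iii)] The vertical rational curves of least degree through a point $x$
form proper families, and only finitely many of them pass through any point
$x'\neq x$.
\end{itemize}
\end{Theorem}

Part i) is \cite[Theorem II.5.8]{Ko}, applied to the pull-back of an ample
divisor on $S$.

\begin{Theorem}[{\cite[Theorem 1.1]{Tk}}]\label{tanaka}
Let $G$ be a regular variety over a field $K$ which is algebraically closed in
the function field of $G$. Let $G'$ be the normalization of
$(G_{\overline K})_{\rm red}$. Then the pull-back of $K_G$ to $G'$ is linearly
equivalent to $K_{G'}+\Delta$, where $\Delta$ is an effective Weil divisor, and
$\Delta=0$ if and only if $G$ is geometrically normal.
\end{Theorem}

In \cite{Tk} this is stated over the perfect closure of $K$; the remaining
extension is separable and changes nothing. In characteristic zero $\Delta=0$.

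\section{A technical construction}\label{sectech}

In this section and the next, $X$ is a regular integral projective $R$-scheme
of dimension $n$, $L$ is an ample line bundle and $U=\PP^d_B\subset X$ is a
linear ruling. The scheme $B$ is regular and integral; we denote its function
field by $K$.

\begin{Lemma}\label{dvr}
Let $V$ be a divisorial valuation ring of $K$. After a linear change of
coordinates, $\PP^d_K\to X$ extends to a linear morphism $\mu:\PP^d_V\to X$.
\end{Lemma}

\begin{proof}
Let $\XX$ be the normalization of the closure of $\PP^d_K\subset X_K$ in $X_V$.
It is finite over $X_V$, since $V$ is excellent, and flat over $V$. Its closed
fiber is a Cartier divisor in a normal scheme, so it has pure dimension $d$ and
no embedded points. Lemma (\ref{flat}) applies.
\end{proof}

\Par\label{chow} \textbf{Chow forms.}
As in \cite{HN}, we compactify $B$ by cycles; over $R$ this is conveniently done
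with resultants. Embed $X$ in $\PP^N_R$ by a power $L^a$. A linear morphism
$\phi:\PP^d_T\to X$ is given by forms $\phi_0,\dots,\phi_N$ of degree $a$. Let
$$
\mathrm{Ch}_\phi(u)=\mathrm{Res}\Big(\sum_j u_{0j}\phi_j,\dots,
\sum_j u_{dj}\phi_j\Big).
$$
At a geometric point of $T$ this polynomial vanishes at $u$ exactly when the
linear forms $u_0,\dots,u_d$ have a common zero on the image of $\PP^d$. In
particular it is not identically zero, and its coefficients define a morphism
$\ch(\phi):T\to\PP^{N'}_R$. This morphism commutes with base change and does not
depend on the coordinates of $\PP^d$.

Let $I\subset X\times_R\PP^{N'}_R$ be the set of pairs $(x,Q)$ such that
$Q(u)=0$ whenever all the $u_i$ vanish at $x$. It is closed, since its complement
is the image of an open subset of a vector bundle. If a point is not on a
$d$-dimensional variety, there are $d+1$ hyperplanes through it with no common
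point on the variety. Hence the geometric fiber of $I$ over $\ch(\phi)$ is the
image of $\phi$.

It follows that the map $B\to\PP^{N'}_R$ given by the ruling is injective on
geometric points. Let $Y$ be the normalization in $K$ of the closure of its
image. It is a projective $R$-scheme of dimension $n-d$ which contains $B$ as an
open subset. The ruling gives a rational map $\gamma:X\dashrightarrow Y$. Let
$\widehat X$ be the closure of its graph:
\begin{equation}
\begin{CD}
\widehat X @>{p}>> Y\\
@V{\rho}VV @.\\
X @.
\end{CD}
\end{equation}
The generic fiber of $p$ is $\PP^d_K$, and it lies over $U$.

Fix a projective embedding of $Y$. As $X$ is locally factorial, $\gamma$ is
given by sections $s_0,\dots,s_r$ of a line bundle $H$ whose base ideal $\bb$
has a zero set $\Phi$ of codimension at least two. The map $\rho$ is the blow-up
of $\bb$. Moreover $\Phi\cap U=\emptyset$ and $H|_U$ comes from $B$.

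\begin{Proposition}\label{sat}
Every geometric fiber of $p$ is irreducible of dimension $d$, and its reduction
has degree one. The set $\rho^{-1}(\Phi)$ is a union of fibers of $p$.
\end{Proposition}

\begin{proof}
Let $y\in Y$ be a non-generic point and $V$ a divisorial valuation ring with
center $y$ and residue field $\kappa$. The morphism $\mu$ of lemma (\ref{dvr})
lifts to $\PP^d_V\to\widehat X$, and the composition
$\Spec V\to Y\to\PP^{N'}_R$ is $\ch(\mu)$, because this holds generically. On
the other hand $\widehat X$ maps into $I$. So the fiber of $p$ over
$\Spec\overline\kappa$ is, as a set, the image of $\PP^d_{\overline\kappa}$.
This proves the first assertion.

The set $\rho^{-1}(\Phi)$ supports a Cartier divisor, so each of its components
$G$ has dimension $n-1$. Since $G$ misses the generic fiber,
$\dim p(G)\leq n-d-1$. Hence all fibers of $G\to p(G)$ have dimension at least
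$d$, and they are whole fibers of $p$.
\end{proof}

The next proposition reduces our problem to the study of $\Phi$. The degree
count in its proof is a variant of the one in \cite[Lemma 2.12]{Fu} and
\cite[section 2]{AM}.

\begin{Proposition}\label{equi}
If $\Phi=\emptyset$, then $Y$ is regular, $E=\gamma_*L$ is locally free of rank
$d+1$ and $(X,L)\simeq(\PP(E),\OO(1))$.
\end{Proposition}

\begin{proof}
Here $\widehat X=X$. Let $y\in Y$ and let $A$ be the strict henselization of
$\OO_{Y,y}$; it is a normal domain with infinite residue field. The scheme
$X_A=X\times_Y\Spec A$ is regular and integral. Let $\Pi$ be its reduced
geometric closed fiber. By proposition (\ref{sat}), a general linear projection
$\Pi\to\PP^d$ from $\PP^N$ is finite and separable of degree $a^d$. We can choose
it over the residue field and lift it to $A$. We obtain a finite morphism
$g:X_A\to\PP^d_A$, which also has degree $a^d$, as we see on the generic fiber.

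Let $\xi$ be the generic point of the closed fiber of $\PP^d_A$. There are $a^d$
distinct geometric points of $X_A$ over $\xi$. So over the strict henselization
$A'$ of the local ring at $\xi$, the algebra $g_*\OO$ splits into $a^d$
torsion-free factors, each of which must have rank one. As $A'$ is normal, each
factor equals $A'$. Thus $A'$ is regular, and so is $\OO_{Y,y}$ by faithful
flatness.

Now $\gamma$ is an equidimensional morphism of regular schemes. It is therefore
flat with Cohen--Macaulay fibers, and lemma (\ref{flat}) applies.
\end{proof}

\section{The locus of indeterminacy}\label{secind}

\Par\label{setup} Assume that $\Phi\neq\emptyset$. Let $F$ be a component of
$\Phi$ of least codimension $c\geq2$ and let $\eta$ be its generic point. We
localize $R$ at the image of $\eta$. This is compatible with the construction
above and does not increase $n$. Then $F$ is a projective variety of dimension
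$n-c$ over the residue field $k$ of $R$. Let $v$ be the order valuation of
$\OO_{X,\eta}$.

\begin{Proposition}\label{gauss}
The ring $V=\OO_v\cap K$ is a divisorial valuation ring of $K$, and its residue
field $\kappa$ has transcendence degree $n-d-1$ over $k$. Let $\pi$ be a
uniformizer of $V$ and $\mu:\PP^d_V\to X$ the morphism of lemma (\ref{dvr}).
Then $\OO_v$ is the local ring of $\PP^d_V$ at the generic point of the closed
fiber, and $J_\mu=(\pi^{c-1})$.
\end{Proposition}

\begin{proof}
The center of $v$ on $\widehat X$ lies in $\rho^{-1}(\Phi)$. So its image
$y\in Y$ is not the generic point, and $V\neq K$. The residue field of $v$ has
transcendence degree $n-1$ over $k$ and at most $d$ over $\kappa$. The first
assertion follows from (\ref{val}).

Since $\mu$ is an isomorphism on the local rings of the generic fiber,
$J_\mu=(\pi^b)$ for some $b\geq0$. By proposition (\ref{sat}) we have
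$p^{-1}(y)\subset\rho^{-1}(\Phi)$, so $\mu$ maps the closed fiber into $\Phi$.
Its image therefore has codimension at least $c$, and lemma (\ref{jac}) gives
$b\geq c-1$. By properness $v$ has a center on $\PP^d_V$, which lies in the
closed fiber. The same lemma gives
$$
c-1=a_X(v)=a_{\PP^d_V}(v)+b\,v(\pi).
$$
Hence $b=c-1$ and $a_{\PP^d_V}(v)=0$. The last equality forces the center of $v$
to have codimension one, so it is the generic point of the closed fiber.
\end{proof}

\Par Write $V$ as the local ring of a regular affine $R$-scheme $B'$ of finite
type along a regular integral divisor $Z=\{\pi=0\}$. Since $\PP^d$ is proper, we
can shrink $B'$ around the generic point of $Z$ so that $\mu$ extends to
$X'=\PP^d_{B'}$, still with $J_\mu=(\pi^{c-1})$. Then $Z$ is an affine
$k$-variety of dimension $n-d-1$. The divisor $D=\PP^d_Z$ dominates $F$, so it
maps to the normalization $\widetilde F$. Thus $D$ carries two maps
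\begin{equation}
\begin{CD}
D @>>> Z\\
@VVV @.\\
\widetilde F @.
\end{CD}
\end{equation}
The horizontal one is a projective bundle. We now show that the vertical one is
an open part of a projective bundle. It is essential that this holds at every
point of $D$ and not only generically. (For a related criterion for blow-ups see
\cite[Theorem 1.1]{ES}.)

\begin{Proposition}\label{open}
The morphism $D\to\widetilde F$ is smooth. Its image $F^\circ$ is regular and
unramified over $X$, so that the conormal sheaf $\CC$ of $F^\circ\to X$ is
locally free of rank $c$. There is an open immersion $D\subset\PP(\CC)$ over
$F^\circ$, and $\OO_{\PP(\CC)}(1)$ is trivial on $D$.
\end{Proposition}

\begin{proof}
Fix a point of $D$. There $\pi$ has order one, so by lemma (\ref{jac}) the sheaf
$\Omega_{X'/X}$ is generated by the differentials of $c-1$ functions
$g_1,\dots,g_{c-1}$. Near the point, $(\mu,g):X'\to\Af^{c-1}_X$ is unramified,
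and so is $D\to\Af^{c-1}_{\widetilde F}$. The latter is a map of $k$-varieties of
dimension $n-1$ with normal target, hence it is \'etale (\cite[18.10.2]{EGA}).
Thus $D\to\widetilde F$ is smooth and $F^\circ$ is open and regular. In the exact
sequence
$$
0\to\Omega_{F^\circ/X}\otimes\OO_D\to\Omega_{D/X}\to\Omega_{D/F^\circ}\to0
$$
the middle term is locally generated by $c-1$ elements and the last is locally
free of rank $c-1$. So the first is zero, and $F^\circ\to X$ is unramified.

Let $A$, $A'$ and $A''$ be the strict henselizations of $X$, $\Af^{c-1}_X$ and
$X'$ at our point and its images, and let $T_1,\dots,T_{c-1}$ be the affine
coordinates. The strict henselization of $F^\circ$ is $A/\mathfrak a$, where
$\mathfrak a$ is generated by $c$ elements $x_0,\dots,x_{c-1}$ of a regular
system of parameters. By what we have seen, $A'\to A''$ is surjective and
induces an isomorphism $A'/\mathfrak aA'\simeq A''/\pi A''$. Hence
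$\mathfrak aA''=\pi A''$. This says that the natural map
$$
\CC\otimes\OO_D\to(\pi)/(\pi^2)\simeq\OO_D
$$
is surjective. It defines a morphism $D\to\PP(\CC)$ along which $\OO(1)$ is
trivial.

We may assume that $x_0A''=\pi A''$. Choose $y_i\in A'$ such that
$x_i-x_0y_i$ maps to zero in $A''$, for $1\leq i\leq c-1$. These $c-1$ elements
are part of a regular system of parameters of $A'$, and
$\dim A'=\dim A''+c-1$. So they generate the kernel of $A'\to A''$, and
$$
(\pi^{c-1})=J_\mu=\big(x_0^{\,c-1}\det(\partial y_i/\partial T_j)\big).
$$
The determinant is therefore a unit. Thus $D\to\PP(\CC)$, which is given by
$(1:y_1:\dots:y_{c-1})$, is \'etale. It is birational, because by proposition
(\ref{gauss}) both function fields are the residue field of $v$. By Zariski's
main theorem it is an open immersion.
\end{proof}

The bound on the dimension will enter only through the following lemma. Its last
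step is a Chern polynomial argument of the kind used by Tango for maps from
projective spaces to Grassmannians (\cite{Tg}).

\begin{Lemma}\label{key}
Let $\CC$ be a vector bundle of rank $c\geq2$ on $\PP^d$, over an algebraically
closed field. Let $W^\circ$ be an open subset of $W=\PP(\CC)$ such that
\begin{itemize}
\item[a)] $W^\circ$ contains a section $\sigma$ of $W\to\PP^d$;
\item[b)] $\OO_W(1)$ is trivial on $W^\circ$;
\item[c)] $W^\circ$ is proper over an affine scheme of finite type of dimension
at most $d$.
\end{itemize}
Then $\det\CC$ is trivial.
\end{Lemma}

\begin{proof}
Let $q:W^\circ\to S=\Spec H^0(W^\circ,\OO)$ be the Stein factorization. It is
proper with connected fibers, and $\dim S\leq d$. The section $\sigma$ is mapped
to a point $o$; put $\Sigma=q^{-1}(o)$, with its reduced structure.

The restriction of $\OO_W(1)$ to the first infinitesimal neighborhood of
$\sigma$ has direct image $\CC$ on $\PP^d$. So b) gives a section
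$\tau\in H^0(\CC)=H^0(\OO_W(1))$ which does not vanish on $\sigma$. It splits
$\CC$ as $\OO\oplus\KK$, and it identifies $\VV=\{\tau\neq0\}$ with the vector
bundle $\Spec\mathrm{Sym}\,\KK$, with zero section $\sigma$.

\smallskip\noindent\textbf{Claim.} $\Sigma=\sigma$.

Since $\Sigma$ is proper and connected and $\OO_W(1)$ is trivial on it, $\tau$
is a non-zero constant on $\Sigma$. So $\Sigma\subset\VV$. Let $\mathbf G_m$ act
on $\VV$ by scaling. The set of $t$ with $t\Sigma\subset W^\circ$ is open, as
$\Sigma$ is proper, and it contains $1$. For such $t$ the set $t\Sigma$ is
proper, connected and contains $\sigma$. As $S$ is affine, $q(t\Sigma)=o$, that
is $t\Sigma\subset\Sigma$. By density this holds for all $t$. A proper subset of
a vector bundle which is invariant under scaling lies in the zero section, and
the claim follows.

\smallskip
Every function $g$ on $S$ vanishing at $o$ has a Taylor expansion along $\sigma$,
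$$
q^*g=\sum_{j\geq1}g_j,\qquad g_j\in H^0(\PP^d,\mathrm{Sym}^j\KK).
$$
Suppose that all the $g_j$, for all $g$, vanish at a point
$u\in\VV\setminus\sigma$. Then the line spanned by $u$ meets $W^\circ$ inside
$\Sigma$, against the claim. Hence the tautological class $\zeta$ of $\PP(\KK)$
is semiample.

Its section ring is $H^0(\VV,\OO)$. The closed set $q(W^\circ\setminus\VV)$ does
not contain $o$, so $q^{-1}(S')\subset\VV$ for some neighborhood $S'$ of $o$.
Thus $H^0(\VV,\OO)$ embeds in $H^0(S',\OO)$ and has transcendence degree at most
$d$. So a multiple of $\zeta$ is pulled back from a variety of dimension at most
$d-1$, and $\zeta^d=0$ in the rational Chow ring
$$
\mathbf Q[h,\zeta]/(h^{d+1},\chi),\qquad
\chi=\zeta^{c-1}-c_1h\,\zeta^{c-2}+\cdots,
$$
of $\PP(\KK)$. Here $h$ is the hyperplane class and $c_ih^i$ are the Chern
classes of $\KK$. In degree $d$ the only relations are the multiples of $\chi$.
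So $\chi$ divides $\zeta^d$ in $\mathbf Q[h,\zeta]$. Hence $\chi=\zeta^{c-1}$
and $c_1=0$.
\end{proof}

\section{Extension of rulings and some general applications}

\begin{Theorem}\label{ext}
Let $X$ be a regular integral scheme, projective over an excellent local ring
$R$, and let $L$ be an ample line bundle on $X$. Let $\PP^d_B\subset X$ be a
linear ruling, and assume that $\dim X\leq 2d+1$. Then there are a regular
projective $R$-scheme $Y$, containing $B$ as a dense open subset, and a vector
bundle $E$ of rank $d+1$ on $Y$, such that $(X,L)\simeq(\PP(E),\OO(1))$ and the
projection to $Y$ extends the ruling.
\end{Theorem}

\begin{proof}
By proposition (\ref{equi}) we have to show that $\Phi$ is empty. Assume that it
is not, and use the notation of section \ref{secind}. Let $P=\PP^d_\kappa$ be the
generic fiber of $D\to Z$ and $\CC_P$ the pull-back of $\CC$ to $P$.

\smallskip\noindent\textbf{Claim 1.} The bundle $\CC_P$ is trivial, and there
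are $z_1,\dots,z_{c-1}\in\kappa$ whose differentials form a basis of
$\Omega_{D/F^\circ}$ at every point of $P$.

Put $\overline P=\PP^d_{\overline\kappa}$ and
$W^\circ=\overline P\times_{F^\circ}D$. By proposition (\ref{open}) this is an
open subset of $\PP(\CC_{\overline P})$ on which $\OO(1)$ is trivial. It contains
the section given by $\overline P\to D$. It is closed in
$\overline P\times_kD$, hence proper over the affine scheme
$Z\times_k\overline\kappa$, which has dimension $n-d-1\leq d$. By lemma
(\ref{key}), $\det\CC_P$ is trivial. The Euler sequence
\begin{equation}\label{euler}
0\to\Omega_{D/F^\circ}|_P\to\CC_P\to\OO_P\to0
\end{equation}
shows that $\det\Omega_{D/F^\circ}|_P$ is trivial too.

The map $P\to X_\kappa$ is birational onto its image, so the function field of
$P$ is generated by $\kappa$ and $k(F)$. We can therefore choose
$z_i\in\kappa$ such that $dz_1\wedge\dots\wedge dz_{c-1}$ is a non-zero section
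of $\det\Omega_{D/F^\circ}|_P$. This section vanishes nowhere, so the $dz_i$ are
a basis everywhere on $P$. Since $H^1(P,\OO_P)=0$, the sequence (\ref{euler})
splits and the claim follows.

\smallskip\noindent\textbf{Claim 2.} There are a complete regular local
$R$-algebra $\Lambda$, of dimension $c$ and with residue field $\kappa$, and a
linear morphism $\psi:\PP^d_\Lambda\to X$ which extends $P\to X$, such that
$\mm_\eta$ generates the maximal ideal of $\PP^d_\Lambda$ at the generic point
$\xi$ of $P$.

After shrinking $Z$, the functions $z_i$ define an \'etale map
$D\to\Af^{c-1}_{F^\circ}$. So $D\to\Af^{c-1}_X$ is unramified, with conormal
sheaf $\CC\otimes\OO_D$. Locally on $D$ such a map is a closed immersion
followed by an \'etale map (\cite[18.4.7]{EGA}). By the lifting property of
\'etale maps, the infinitesimal neighborhoods of $D$ do not depend on this
factorization, and they glue. Localizing them at the generic point of $Z$ we get
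thickenings $P=P_0\subset P_1\subset\cdots$, with compatible maps to $X$. Since
$D$ and $X$ are regular, the ideal of $P_{i-1}$ in $P_i$ is
$\mathrm{Sym}^i\CC_P$, which is a trivial bundle.

Let $\Lambda_i=H^0(P_i,\OO)$ and $\Lambda=\varprojlim\Lambda_i$. As
$H^1(P,\OO_P)=0$, the maps $\Lambda_i\to\Lambda_{i-1}$ are surjective, and the
graded ring of $\Lambda$ is a polynomial ring in $c$ variables over $\kappa$. So
$\Lambda$ is a complete regular local ring of dimension $c$. As
$H^1(P,\OO_P(1))=0$, the coordinates of $P$ lift to compatible sections of $L$
on the $P_i$. They define maps $P_i\to\PP^d_{\Lambda_i}$, which are isomorphisms
on the graded sheaves and hence isomorphisms. The maps $P_i\to X\subset\PP^N_R$
are now given by compatible forms of degree $a$ with coefficients in
$\Lambda_i$. Their limits define $\psi$. It is linear because $\psi^*L$ has
degree one on $P$. Finally $\mm_\eta$ generates $\CC_P$ at $\xi$, and the claim
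follows from Nakayama's lemma.

\smallskip
The local rings at $\eta$ and $\xi$ are regular of the same dimension. So $\psi$
is flat at $\xi$, and in particular dominant.

Consider now the line bundle $H$ and the sections $s_j$ which define $\gamma$.
The bundle $\mu^*H$ is trivial on the generic fiber of $\PP^d_V$, hence on $P$.
Therefore $\psi^*H$ is trivial, and the $\psi^*s_j$ are elements
$b_j\in\Lambda$, not all zero. Let $K'$ be the fraction field of $\Lambda$. Then
$\psi$ maps $\PP^d_{K'}$ into $X\setminus\Phi$, and $\gamma\psi$ factors on
$\PP^d_{K'}$ through the point
$$
\beta=(b_0:\dots:b_r):\Spec K'\to Y.
$$
Since $\psi$ is dominant, $\beta$ lies over the generic point of $Y$. So $\psi$
induces a $K'$-morphism $\PP^d_{K'}\to\PP^d_K\times_KK'$. It preserves $\OO(1)$,
so it is an isomorphism. Hence the composition of $\beta$ with $Y\to\PP^{N'}_R$
is the restriction of $\ch(\psi)$, which is defined on all of $\Spec\Lambda$.

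As $Y\to\PP^{N'}_R$ is finite and $\Lambda$ is normal, $\beta$ extends to
$\Spec\Lambda$. This means that the ideal $(b_0,\dots,b_r)$ of $\Lambda$ is
principal. So $\bb$ generates a principal ideal in the local ring at $\xi$. But
$\bb_\eta$ is $\mm_\eta$-primary, so by claim 2 this principal ideal is primary
to the maximal ideal of a local ring of dimension $c\geq2$. This is a
contradiction.
\end{proof}

The first two applications hold in mixed characteristic. Note that in the first
nothing is assumed about the singularities of the special fiber.

\begin{Corollary}\label{models}
Let $X$ be regular, flat and projective over an excellent discrete valuation
ring $R$, with an ample line bundle $L$. Assume that the generic fiber is
$(\PP(E_0),\OO(1))$, where $E_0$ is a vector bundle on a projective variety
$Y_0$ with $\mathrm{rank}\,E_0>\dim Y_0\geq1$. Then
$(X,L)\simeq(\PP(E),\OO(1))$ for a vector bundle $E$ on a regular projective
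model $Y$ of $Y_0$. If $X$ is smooth over $R$, so is $Y$.
\end{Corollary}

\begin{proof}
With $d=\mathrm{rank}\,E_0-1$ we have $\dim X=1+\dim Y_0+d\leq2d+1$, and theorem
(\ref{ext}) applies.
\end{proof}

\begin{Corollary}\label{local}
Let $R$ be a normal excellent local domain of dimension at most $d+1$. Let $X$
be a regular integral projective $R$-scheme with an ample line bundle $L$ and
generic fiber $(\PP^d,\OO(1))$. If all the curves in the closed fiber are
numerically proportional on $X$, then $R$ is regular and $X\simeq\PP^d_R$.
\end{Corollary}

\begin{proof}
By theorem (\ref{ext}), $X$ is a projective bundle over a regular scheme $Y$,
which is projective and birational over $\Spec R$. The pull-back of an ample
line bundle on $Y$ has degree zero on some curve of the closed fiber, hence on
all of them. So $Y$ is finite over $\Spec R$, and $Y=\Spec R$.
\end{proof}

For complex varieties and very ample $L$ the next statement is
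\cite[Theorem 1.7]{Ei}.

\begin{Corollary}\label{ein}
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically
closed field, with an ample line bundle $L$. Let $P\simeq\PP^d$ be a subvariety
with trivial normal bundle and $L|_P\simeq\OO(1)$. If $2d>n$, then
$(X,L)\simeq(\PP(E),\OO(1))$ for a vector bundle $E$ on a smooth variety, and
$P$ is a fiber.
\end{Corollary}

\begin{proof}
The Hilbert scheme is smooth of dimension $n-d<d$ at $[P]$. Over a small
connected affine neighborhood $B$ of $[P]$ the universal family is $\PP^d_B$, and
the evaluation $\PP^d_B\to X$ is linear and \'etale. By theorem (\ref{ext}) it is
enough to show that distinct members $P_t$ are disjoint, for then the evaluation
is an open immersion.

Let $Q$ be a connected component of $P_t\times_X\PP^d_B$. It is \'etale over
$P_t$ and proper over $B$. As $d>\dim B$, it contains a complete integral curve
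$C$. Suppose that a non-zero regular function on $Q$ vanishes on $C$, and let
$l\geq1$ be the least of its orders at the closed points of $C$. Its $l$-jet is a
non-zero section of $\mathrm{Sym}^l\Omega_{P_t}$ on $C$. This is impossible,
since $\mathrm{Sym}^l\Omega_{P_t}$ is a subbundle of a sum of copies of
$\OO(-l)$. So all regular functions on $Q$ are constant, and $Q$ maps to a single
point $t'\in B$. Then $P_t\cap P_{t'}$ has dimension $d$, and $t'=t$.
\end{proof}

\begin{Remark}\label{sharp}
The following standard examples exist over every field. Let
$$
X=\{x_0y_0+\dots+x_{d+1}y_{d+1}=0\}\subset\PP^{d+1}\times\PP^{d+2},
\qquad L=\OO(1,2).
$$
Then $X$ is smooth of dimension $2d+2$ and $K_X+(d+1)L=\OO(0,d)$. So the second
projection is a scroll with $n=2m-2$. Its fiber over $(0:\dots:0:1)$ is
$\PP^{d+1}$, which is not a $\PP^d$-bundle. Thus the bounds in theorems
(\ref{ext}) and (\ref{main}) are sharp. The hypersurface
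$\{x_0y_0+x_1y_1=0\}\subset\PP^{d+1}\times\PP^2$, of dimension $d+2$, shows in
the same way that it is not enough to assume $X$ normal.
\end{Remark}

\section{Main theorem}\label{secmain}

We can now prove the conjecture of Beltrametti and Sommese with no restriction
on the characteristic and no separability assumption.

\begin{Theorem}\label{main}
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically
closed field of any characteristic, and $L$ an ample line bundle on $X$. Let
$f:X\to Y$ be a scroll over a normal variety of dimension $m$, and put $d=n-m$.
Then
\begin{itemize}
\item[1)] the generic fiber of $f$ is $(\PP^d_K,\OO(1))$, where $K$ is the
function field of $Y$;
\item[2)] outside a closed subset of codimension at least $d+2$ in $Y$, the
variety $Y$ is smooth, $f_*L$ is locally free and $X\simeq\PP(f_*L)$;
\item[3)] if $n\geq2m-1$, then $Y$ is smooth and
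$(X,L)\simeq(\PP(E),\OO(1))$ for an ample vector bundle $E$ of rank $d+1$ on $Y$.
\end{itemize}
\end{Theorem}

\begin{proof}[Proof of part 1)]
For a smooth generic fiber this is the Kobayashi--Ochiai theorem, which was
extended to all characteristics in \cite{KK}. Like that paper, we use the lines
through a point.

The generic fiber $G$ is regular and $K_G=-(d+1)L$. Since $f_*\OO_X=\OO_Y$, the
field $K$ is algebraically closed in the function field of $G$; in particular $G$
is geometrically irreducible. With the notation of theorem (\ref{tanaka}),
\begin{equation}\label{cond}
K_{G'}+\Delta\sim-(d+1)L .
\end{equation}
It is enough to prove that $(G',L)\simeq(\PP^d,\OO(1))$. Indeed this forces
$\Delta=0$, so $G_{\overline K}=G'$, and $|L|$ maps $G$ isomorphically to
$\PP^d_K$. For $d=1$ the assertion is immediate from (\ref{cond}), so let
$d\geq2$.

After extending the ground field to $\overline K$, the scheme $G_{\overline K}$
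becomes a closed fiber of $f$. Let $x$ be a smooth point of its reduction; we
view it also as a point of $G'$. By theorem (\ref{mori}) there is a rational
curve $C$ through $x$ in this fiber, and we take one of least degree. Its
deformations in $X$ through $x$ stay in the fiber. They give a normal projective
variety $T$, a $\PP^1$-bundle $q:\UU\to T$ with a section $\sigma$, and a
morphism $e:\UU\to X$ which contracts $\sigma$ to $x$ and has finite fibers over
$X\setminus\{x\}$ (see \cite[II.2]{Ko}). We have
$$
(d+1)L\cdot C-2\leq\dim T\leq d-1 .
$$
Hence $L\cdot C=1$ and $\dim T=d-1$, and $e$ lifts to a surjection
$e:\UU\to G'$.

Write $e^*L=\sigma+q^*M$. As $e^*L$ is trivial on $\sigma$, for every subvariety
$T_1\subset T$ of dimension $i$ we have
$M^i\cdot T_1=(e^*L)^{i+1}\cdot q^{-1}(T_1)>0$. So $M$ is ample. From now on we
omit pull-backs. Since $(e,q)$ is finite, $L+M$ is ample on $\UU$. Let
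$\widehat G$ be the blow-up of $G'$ at $x$, with exceptional divisor
$D\simeq\PP^{d-1}$.

\smallskip\noindent\textbf{Claim.} $\mm_x\OO_\UU=\OO_\UU(-\sigma)$.

Write $\mm_x\OO_\UU=\mathfrak c\cdot\OO_\UU(-\sigma)$ and let $\UU'$ be the
blow-up of the ideal $\mathfrak c$, with exceptional Cartier divisor $N$. Then
$\UU'$ maps onto $\widehat G$, and $L-D=M-N$ on $\UU'$. The support of $N$ is
mapped into $D$. So on this support $L$ is trivial, $M$ and $M-N$ are nef, and
$bM-N$ is ample for $b\gg0$. If $N\neq0$, the numbers
$N\cdot M^i\cdot(M-N)^{d-1-i}$ are therefore non-negative and not all zero. Since
$M^d=0$, we would get
$$
(M-N)^d=-\sum_{i=0}^{d-1}N\cdot M^i\cdot(M-N)^{d-1-i}<0 .
$$
But $(M-N)^d=(\deg e)(L^d-1)\geq0$, where $L^d$ is computed on $G'$. So $N=0$,
which is the claim. We also see that $L^d=1$.

\smallskip
We now have a surjection $\UU\to\widehat G$ which pulls $L-D$ back to $M$. It is
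finite and $2L-D$ is ample, because $L+M$ is ample. As $\widehat G$ is normal,
taking norms shows that $L-D$ is semiample. Let $h:\widehat G\to T'$ be the
associated contraction, with $h_*\OO=\OO$. The variety $T'$ is normal of
dimension $d-1$, and $D\to T'$ is finite; let $\delta$ be its degree. The generic
fiber $\Gamma$ of $h$ is a regular curve with $h^0(\OO_\Gamma)=1$, on which both
$L$ and $D$ have degree $\delta$. By (\ref{cond}),
$$
-2\leq\deg K_\Gamma\leq-(d+1)\delta+(d-1)\delta=-2\delta .
$$
Hence $\delta=1$, $T'\simeq D\simeq\PP^{d-1}$ and $\Gamma$ is a projective line.

The section $D$ is $h$-ample and has degree one on $\Gamma$. So all fibers of $h$
are curves, and the pull-back of a prime divisor of $T'$ is a prime divisor.
Thus every Weil divisor which misses $\Gamma$ is a pull-back. Since $L-D$ is
trivial on $\Gamma$ and restricts to $\OO(1)$ on $D$, it is $h^*\OO(1)$.
Consequently $L$ has $d$ independent sections on $G'$ whose only common zero is
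$x$. The same argument at a second point gives a section which does not vanish
at $x$. So $h^0(G',L)\geq d+1$, and lemma (\ref{degone}) concludes.
\end{proof}

\begin{proof}[Proof of part 2)]
Let $y\in Y$ be a point of codimension at most $d+1$. We have to prove the
assertion over a neighborhood of $y$. Put $R=\OO_{Y,y}$. The scheme
$X\times_Y\Spec R$ is regular of dimension at most $2d+1$, and by part 1) the map
$f$ gives it a linear ruling. We apply theorem (\ref{ext}) and spread out the
result. Over a neighborhood $Y^\circ$ of $y$ the map $f$ then factors as
$$
\PP(E)\longrightarrow Y'\stackrel{g}{\longrightarrow}Y^\circ ,
$$
where $L=\OO(1)$, $Y'$ is smooth and $g$ is projective and birational. The fiber
of $g$ over $y$ has dimension at most $d$, because $\dim R\leq d+1$. After
shrinking $Y^\circ$ this holds for all fibers. We show that $g$ contracts no
curve; it is then an isomorphism, since $Y$ is normal.

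Suppose the contrary, and compactify $Y'$ over $Y$ in order to use theorem
(\ref{mori}). The canonical bundle formula gives $K_{Y'}+\det E=g^*H$, and $E$ is
ample of rank $d+1$ on every complete curve. So $-K_{Y'}$ is positive on the
contracted curves, and there is a contracted rational curve $C$. Take one of
least degree. Since $-K_{Y'}\cdot C=\det E\cdot C\geq d+1$, it lies in a
component of $\mathrm{Hom}(\PP^1,Y')$ of dimension at least $m+d+1$.

By theorem (\ref{mori}), iii), the evaluation at $0$ and $\infty$ has general
fiber of dimension one on this component. Its image thus has dimension at least
$m+d$. But the image consists of pairs of points of the exceptional locus which
lie in the same fiber of $g$, and such pairs form a set of dimension at most
$(m-1)+d$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of part 3)]
The inequality $n\geq2m-1$ means that $m\leq d+1$, so the closed subset of
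part 2) is empty. The bundle $E=f_*L$ is ample because $L$ is.
\end{proof}

\end{document}
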